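\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Rep}{\mathrm{Rep}}
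\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Maps}{\mathrm{Maps}}
\newcommand{\IndCoh}{\mathrm{IndCoh}}
\newcommand{\CohSpr}{\mathrm{CohSpr}}
\newcommand{\cInd}{\mathrm{c}\mbox{-}\mathrm{Ind}}

\title[On the integral categorical local Langlands correspondence]{On the integral categorical local Langlands correspondence for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $F$ is a non-Archimedean local field and $\ell$ is any prime different from its residue characteristic, we show that the derived category of smooth representations of $\GL_n(F)$, with coefficients in $\overline\FF_\ell$ or in a ring of $\ell$-adic integers, embeds fully faithfully into ind-coherent sheaves on the stack of Langlands parameters. There is no further condition on $\ell$, on $n$, or on the depth. The proof compares two Bruhat filtrations, one on each side of the correspondence, whose leading terms are both gamma factors. The same method identifies the derived Iwahori--Hecke algebra of any split reductive group with the endomorphism algebra of the coherent Springer sheaf.
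\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-Archimedean local field with residue field $\FF_q$ of characteristic $p$, let $\ell\neq p$ be a prime, and put $R=W(\overline\FF_\ell)[\sqrt q]$. The $n$-dimensional Langlands parameters of $F$ form an algebraic stack $\LS_n$ over $R$. In 2014, Emerton--Helm \cite{EH} proposed that the local Langlands correspondence varies in families. In 2018, Helm--Moss \cite{HM} proved that the ring of functions on $\LS_n$ is the center of the category of smooth $R[\GL_n(F)]$-modules. One would like to recover from $\LS_n$ the category itself. The following conjecture is due in various forms to Hellmann \cite{Hel}, Ben-Zvi--Chen--Helm--Nadler \cite{BCHN}, Zhu \cite{Zhu20} and Fargues--Scholze \cite{FS}. The last two sources formulate it with integral coefficients.

\begin{con}\label{con:main}
For every Noetherian $R$-algebra $A$ there is a fully faithful functor
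\[
\LL_n\colon \Rep(\GL_n(F),A)\hookrightarrow\IndCoh(\LS_{n,A})
\]
which preserves colimits and compact objects, is linear over the Bernstein center, sends the Gelfand--Graev representation to the structure sheaf, and carries parabolic induction to spectral Eisenstein series.
\end{con}

With complex coefficients such an embedding was constructed in \cite{BCHN}. Hansen--Mann \cite{HaMa} have studied the full conjecture of Fargues--Scholze with $\overline\QQ_\ell$-coefficients, and Zou \cite{Zou} has treated parameters satisfying a genericity condition integrally. Zhu \cite{Zhu25} constructed the correspondence in depth zero over $\overline\QQ_\ell$ for all unramified groups, and on the unipotent block over $\overline\FF_\ell$ for $\ell$ large relative to the Coxeter number. Sempliner--Yang \cite{SY} recently showed how much the non-banal case knows: they deduced from Zhu's functor that commuting schemes are normal and Cohen--Macaulay. For small $\ell$, however, even the unipotent functor in their work depends on an assumed form of local geometric Langlands. As far as we know, Conjecture \ref{con:main} has remained open, both for small $\ell$ and over $R$ itself.

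Our main result settles it.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Conjecture \ref{con:main} holds for every $F$, every $n$, and every $\ell\neq p$.
\end{thm}

The proof uses neither affine Hecke categories nor the Fargues--Fontaine curve. We now explain it. For a composition $\lambda$ of $n$, let $\Pi_\lambda$ be the parabolic induction of the Gelfand--Graev representation of the Levi subgroup of type $\lambda$. These objects are projective generators. Their spectral counterparts are the parabolic Springer complexes
\[
\cF_\lambda=(\LS_{\hat Q_\lambda}\to\LS_n)_*\cO .
\]
We must show that $R\Hom(\cF_\lambda,\cF_\mu)$ lies in degree zero and equals $\Hom(\Pi_\lambda,\Pi_\mu)$, compatibly with composition.

Both spaces are filtered by parabolic double cosets. On the representation side this is the geometric lemma. On the spectral side it comes from a stratification, and a weight argument kills all contributions of the normal directions (Theorem \ref{thm:spectral}). In both cases the graded pieces are free of rank one over Bernstein centers of Levi subgroups. Next, Whittaker coinvariants and global sections embed the two spaces in one module $\Hom_R(\fZ_\lambda,\fZ_\mu)$, where $\fZ_\lambda$ is the center for the Levi subgroup of type $\lambda$. The leading terms can be computed at general points of characteristic zero. They are inverses of Shahidi's local coefficients on one side, and of Lefschetz determinants on the other. These agree up to an epsilon factor, which is a unit in the integral Bernstein center. Finally, a category of operators with these leading terms is unique (Proposition \ref{prop:unique}).

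For principal series the argument works for every split group. It gives the isomorphisms of Hecke algebras predicted in \cite[\S4.4]{Zhu20}, including at bad primes.

\begin{thm}[Theorem \ref{thm:ps}, Corollary \ref{cor:hecke}]\label{thm:intro2}
Let $G$ be a split reductive group over $F$, and let $\ell\ne p$ be arbitrary. The subcategory of $\Rep(G(F),R)$ generated by the principal series, of any depth, embeds fully faithfully in $\IndCoh(\LS_{\hat G})$. If $I\supset I(1)$ are an Iwahori subgroup and its pro-$p$ radical, there are isomorphisms of algebras
\[
R\End(\cInd_{I(1)}^{G(F)}R)\simeq R\End(\CohSpr^{\mathrm{tame}}),\qquad
R\End(\cInd_{I}^{G(F)}R)\simeq R\End(\CohSpr^{\mathrm{unip}}).
\]
\end{thm}

\begin{rmk}
We do not compare our functor with those of \cite{FS} or \cite{Zhu25}, and we do not treat inner forms. We also do not prove that the complexes $\cF_\lambda$ lie in degree zero; see \cite{SY} for results of that kind.
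\end{rmk}

Several of the ingredients have close precedents. Comparing two categories through a faithful Whittaker functor is Soergel's method \cite{Soe}. The weight argument is of the kind used for derived categories of GIT quotients and for categorical Hall algebras \cite{HL,PT}, and spectral Eisenstein series are also central to \cite{HaMa}. The spanning set in Proposition \ref{prop:unique} is modeled on bases of convolution algebras \cite{CG} and of affine Schur algebras \cite{MS}.

\subsection{Notation and conventions}
We write $\Rep$ for the derived $\infty$-category of smooth representations and $\Rep^\heartsuit$ for its heart. Stacks, fiber products and functors on sheaves are derived. The category $\IndCoh$ is the product, over connected components, of the ind-completions of the bounded coherent categories.

Let $K$ be an algebraic closure of $R[1/\ell]$. We identify $K$ with $\mathbb C$ so that $\sqrt q>0$. Parabolic induction $i_Q$ and Jacquet functors $r_Q$ are normalized, and $\bar Q$ is the opposite parabolic. Class field theory matches geometric Frobenius $\Fr$ with a uniformizer. We fix a character $\psi\colon F\to R^\times$ with conductor $\cO_F$. Haar measures on unipotent groups give compact open subgroups volume a power of $p$. We often write $G$ for $G(F)$.

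\section{Preliminaries on representation theory}\label{sec:rep}

\subsection{The Bernstein center}
Fix an open subgroup of wild inertia which is normal in $W_F$, and divide by it. Let $P$ be the resulting finite wild inertia group. Choose an arithmetic Frobenius $\Phi$ and a lift $s$ of a generator of tame inertia. Let $\cI=\langle P,s\rangle$ and $\cW=\langle P,s,\Phi\rangle$ be the abstract groups they generate. Then $\cW$ is the ascending HNN extension of $\cI$ defined by conjugation by $\Phi$. For a smooth affine group $H/R$ put
\[
\LS_H=\Maps(B\cW,BH)=Y_H/H,
\]
where $Y_H$ is the affine derived scheme of homomorphisms $\cW\to H$.

As the chosen subgroup shrinks, these stacks are open and closed in one another, and they exhaust the stack of Langlands parameters \cite{DHKM1,Zhu20}. All our constructions respect these inclusions. We therefore keep the subgroup fixed from now on.

\begin{thm}\label{thm:known}
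Let $M$ be a product of general linear groups.
\begin{enumerate}
\item \textup{(\cite{DHKM1}, \cite[Chapter VIII]{FS})} The scheme $Y_{\hat M}$ is classical, reduced and flat over $R$. The complex $\fZ_M\coloneqq R\Gamma(\LS_{\hat M},\cO)$ lies in degree zero. The $K$-points of $\fZ_M$ are the semisimple parameters.
\item \textup{(\cite{HM})} The local Langlands correspondence identifies $\fZ_M$ with a direct factor of the center of $\Rep(M,R)^\heartsuit$, compatibly with parabolic induction.
\item \textup{(\cite{Helm})} On the corresponding factor of $\Rep(M,R)^\heartsuit$, the exact functor $\VV$ of Whittaker coinvariants is represented by the component $\Gamma_M$ of the Gelfand--Graev representation. Moreover $\End(\Gamma_M)=\fZ_M$.
\end{enumerate}
\end{thm}

We work in the factors singled out in (2). For a parabolic $Q$ with Levi $M$, the functor $i_Q$ has left adjoint $r_Q$ and right adjoint $r_{\bar Q}$; the second statement holds for any reductive group \cite{Dat,DHKM2}. There is also a natural isomorphism $\VV\circ i_Q\simeq\VV$, given by the Jacquet integral over the open cell \cite{BZ,Vig}. By (3) and Yoneda's lemma, for $G$ a product of general linear groups,
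\begin{equation}\label{eq:rGamma}
r_Q\Gamma_G\simeq\Gamma_M .
\end{equation}

Let $G=\GL_n$. For a composition $\lambda$ of $n$, let $Q_\lambda$ be the upper block triangular parabolic of type $\lambda$. Write $\fZ_\lambda$ and $\Gamma_\lambda$ for the objects attached to its Levi, and put $\Pi_\lambda=i_{Q_\lambda}\Gamma_\lambda$. We fix a generator of the free rank one $\fZ_\lambda$-module $\VV\Pi_\lambda$, so that $\VV\Pi_\lambda=\fZ_\lambda$.

\begin{lemma}\label{lem:gen}
The objects $\Pi_\lambda$ are compact projective generators.
\end{lemma}
\begin{proof}
The object $\Pi_\lambda$ represents $\VV\circ r_{\bar Q_\lambda}$, which is exact and commutes with direct sums. By the Bernstein--Zelevinsky filtration, which is valid over $R$ \cite[\S3]{EH}, a non-zero representation has a non-zero derivative of positive order. Iterating, we find that $\VV\circ r_{\bar Q_\lambda}$ does not vanish on it for some $\lambda$.
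\end{proof}

\subsection{Kernels}\label{ss:kernels}
Let $\rho=\bigoplus_{a\in\Sigma}\rho_a$ be an $n$-dimensional parameter over $K$, with each $\rho_a$ irreducible. Call $\rho$ \emph{regular} if for $a\ne b$ the representation $\rho_b$ is isomorphic neither to $\rho_a$ nor to $\rho_a\otimes|\cdot|$. A \emph{$\lambda$-labeling} of a regular $\rho$ is a function $\alpha$ on $\Sigma$ with $\sum_{\alpha(a)=i}\dim\rho_a=\lambda_i$ for all $i$. It is the same thing as a $K$-point of $\fZ_\lambda$ above $\rho$, and also as a $\rho$-stable flag of type $\lambda$. Constituents can be twisted independently by unramified characters, so these points are Zariski dense. By Theorem \ref{thm:known}(1), an element of $\fZ_\lambda$ is determined by its values on them.

Let $\alpha$ be a $\lambda$-labeling and $\beta$ a $\mu$-labeling of the same $\rho$. Their \emph{position} is the matrix $w$ with entries
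\[
w_{ij}=\sum_{\alpha(a)=i,\ \beta(a)=j}\dim\rho_a .
\]
Matrices with row sums $\lambda$ and column sums $\mu$ index the orbits of $Q_\lambda$ on $G/Q_\mu$. The orbit of $w$ has dimension
\[
d(w)=\sum_{i\le i',\ j>j'}w_{ij}w_{i'j'} .
\]
Let $\fZ_w$ be the ring attached to $\prod_{i,j}\GL_{w_{ij}}$. The pairs $(\alpha,\beta)$ in position $w$ form a dense set of $K$-points of $\fZ_w$.

For a semisimple parameter $\tau$ containing neither $1$ nor $|\cdot|$, put
\begin{equation}\label{eq:kappa}
\kappa(\tau)=\frac{\det(1-\Fr\mid\tau^{\cI})}{\det(1-q\Fr\mid\tau^{\cI})}\in K^\times,
\end{equation}
and define
\begin{equation}\label{eq:c}
c(\alpha,\beta)=\prod_{\alpha(b)<\alpha(a),\ \beta(b)\ge\beta(a)}\kappa(\rho_b\otimes\rho_a^\vee)^{-1}.
\end{equation}

An $R$-linear map $\theta\colon\fZ_\lambda\to\fZ_\mu$ \emph{has a kernel} if there are scalars $\theta(\beta,\alpha)\in K$ such that
\[
(\theta f)(\beta)=\sum_\alpha\theta(\beta,\alpha)f(\alpha)
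\]
for every regular $\rho$, every $\mu$-labeling $\beta$ of $\rho$, and every $f$. The map and its kernel determine each other. We say that $\theta$ has \emph{order at most $d$} if its kernel vanishes on all positions $w$ with $d(w)>d$. Its \emph{$w$-symbol} is the restriction of the kernel to pairs in position $w$.

\begin{defn}\label{def:schur}
A \emph{Schur system} is a collection of submodules $\cH(\lambda,\mu)\subseteq\Hom_R(\fZ_\lambda,\fZ_\mu)$ with the following properties.
\begin{enumerate}
\item It is closed under composition, and its elements have kernels.
\item For every $d$, the tuples of $w$-symbols with $d(w)=d$ of its elements of order at most $d$ form exactly the module $\bigoplus_{d(w)=d}c\cdot\fZ_w$.
\end{enumerate}
\end{defn}

\subsection{The geometric lemma}

\begin{prop}\label{prop:rep}
The functor $\VV$ is injective on $\Hom(\Pi_\lambda,\Pi_\mu)$, and the images of these modules form a Schur system.
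\end{prop}
\begin{proof}
Write $Q=MN$ for $Q_\lambda$ and $Q'=M'N'$ for $Q_\mu$.

\emph{The filtration.} A map $\theta\colon\Pi_\lambda\to\Pi_\mu$ is the same as a map $\theta^\flat\colon r_{Q'}i_Q\Gamma_M\to\Gamma_{M'}$. The union of the double cosets with $d(w)>d$ is open in $G$. Let $\Fil_d$ consist of the $\theta$ such that $\theta^\flat$ kills the functions supported on this union.

To describe the contribution of a given $w$, conjugate $Q'$ by a permutation matrix so that the double coset becomes $QQ'$. Put $L=M\cap M'$, so that $\fZ_L=\fZ_w$. By the geometric lemma \cite{BZ,Vig}, the corresponding subquotient of $r_{Q'}i_Q\Gamma_M$ is $i^{M'}_{M'\cap Q}\,r^M_{M\cap Q'}\Gamma_M$. It is projective by \eqref{eq:rGamma}. Second adjointness and \eqref{eq:rGamma} now give
\begin{equation}\label{eq:gr}
\Fil_d/\Fil_{d-1}=\bigoplus_{d(w)=d}\Hom_L\bigl(r^M_{M\cap Q'}\Gamma_M,\ r^{M'}_{M'\cap\bar Q}\Gamma_{M'}\bigr)\simeq\bigoplus_{d(w)=d}\fZ_w .
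\end{equation}

\emph{Kernels.} For a labeling $\alpha$ of a regular $\rho$, let $\sigma_\alpha$ be the fiber of $\Gamma_M$ at $\alpha$. Only one irreducible representation has the supercuspidal support $\alpha$, and it is generic. As $\VV\sigma_\alpha$ is a line, $\sigma_\alpha$ is that representation. The $i_Q\sigma_\alpha$ are all isomorphic to one irreducible representation $\pi$, whose Jacquet module along any parabolic with Levi $M$ is $\bigoplus_\alpha\sigma_\alpha$.

By second adjointness, every map $\Pi_\lambda\to\pi$ is uniquely a sum of maps factoring through the $i_Q\sigma_\alpha$. Thus $\theta$ induces maps $\theta_{\beta\alpha}\colon i_Q\sigma_\alpha\to i_{Q'}\sigma_\beta$. Their effects on Whittaker lines form a kernel for $\VV\theta$. In $r_{Q'}i_Q\sigma_\alpha$, the summand $\sigma_\beta$ occurs in the subquotient indexed by the position of $(\alpha,\beta)$. Hence $\VV\theta$ has order at most $d$ when $\theta\in\Fil_d$.

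\emph{Symbols.} Let $\theta\in\Fil_d$ have component $f\in\fZ_w$ in \eqref{eq:gr}. Let $(\alpha,\beta)$ be in position $w$, and let $\tau$ be the fiber of $\Gamma_L$ at this point. The isomorphisms \eqref{eq:rGamma} used in \eqref{eq:gr} give, by adjunction, maps
\[
\Gamma_M\to i^M_{M\cap Q'}\Gamma_L,\qquad \Gamma_{M'}\to i^{M'}_{M'\cap\bar Q}\Gamma_L .
\]
By Theorem \ref{thm:known}(3), each corresponds to a generator over $\fZ_L$ of the Whittaker module of its target. They induce isomorphisms
\[
\iota\colon i_Q\sigma_\alpha\to i_{Q_1}\tau,\qquad \iota'\colon i_{Q'}\sigma_\beta\to i_{Q_2}\tau,
\]
where $Q_1=(M\cap Q')N=LN_1$ and $Q_2=(M'\cap\bar Q)N'=LN_2$. On Whittaker lines, $\iota$ and $\iota'$ act by the values of fixed units of $\fZ_w$.

Let $J\colon i_{Q_1}\tau\to i_{Q_2}\tau$ be the standard intertwining operator. We claim that
\begin{equation}\label{eq:J}
\iota'\circ\theta_{\beta\alpha}=f(\alpha,\beta)\,J\circ\iota .
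\end{equation}
Both sides lie in a one-dimensional space. Take $\phi\in i_Q\sigma_\alpha$ supported in the union of $QQ_2$, which is open in $QQ'$, and the double cosets $w'$ with $d(w')>d$. The isomorphism of the geometric lemma integrates $\phi$ over $(N'\cap Q)\backslash N'$. The second adjunction then integrates over the open cell, that is, over $M'\cap\bar N$. Therefore
\[
(\iota'\theta_{\beta\alpha}\phi)(1)=f(\alpha,\beta)\int_{(N_1\cap N_2)\backslash N_2}(\iota\phi)(x)\,dx .
\]
This is the integral which defines $J$ \cite[IV.1]{Wal}, and it is non-zero for some such $\phi$. This proves \eqref{eq:J}.

The blocks $(i,j)$ and $(i',j')$ of $L$ occur in this order in $Q_1$ and in the opposite order in $Q_2$ exactly when $i<i'$ and $j\ge j'$. The operator $J$ acts on Whittaker lines by the inverse of the local coefficient. Local coefficients are multiplicative, and for general linear groups they are Rankin--Selberg gamma factors (\cite{Sha81,Sha84}, and \cite{HLo} in positive characteristic). The local Langlands correspondence preserves these factors. So $J$ acts by
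\[
\prod_{\alpha(b)<\alpha(a),\ \beta(b)\ge\beta(a)}\gamma(0,\rho_b\otimes\rho_a^\vee,\psi)^{-1},
\]
up to a power of $p$ and a value of the central character of $\tau$, both of which are given by units of $\fZ_w$. We apply Proposition \ref{prop:gamma} to the tensor products of pairs of blocks. It shows that the $w$-symbol of $\VV\theta$ is $u\,c\,f$, for a unit $u\in\fZ_w^\times$ independent of $\theta$.

Thus the symbols embed $\Fil_d/\Fil_{d-1}$, with image $\bigoplus c\cdot\fZ_w$. It follows that $\VV$ is injective, and that $\Fil_d$ consists of all the elements of order at most $d$.
\end{proof}

\section{Coherent Springer complexes}\label{sec:spec}

In this section $\hat G$ is any split reductive group over $R$, with maximal torus $\hat T$. All subgroups contain $\hat T$.

\subsection{Dualizing complexes}
Since $|P|$ is invertible in $R$, the cohomology $R\Gamma(\cI,V)$ is computed by a two-term complex with terms $V^P$. Frobenius acts on it through the endomorphism $\varphi$ which sends a cochain $z$ to $\Phi^{-1}z(\Phi\,\cdot\,\Phi^{-1})$, and
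\[
R\Gamma(\cW,V)=\mathrm{fib}\bigl(1-\varphi\colon R\Gamma(\cI,V)\to R\Gamma(\cI,V)\bigr).
\]
For a semisimple parameter $\tau$ over $K$, both $H^0(\cI,\tau)$ and $H^1(\cI,\tau)$ are isomorphic to $\tau^{\cI}$, and $\varphi$ acts on them by $\Fr$ and $q\Fr$ respectively. So if $\tau$ contains neither $1$ nor $|\cdot|$, then $R\Gamma(\cW,\tau)=0$ and
\begin{equation}\label{eq:lef}
\kappa(\tau)=\det\bigl(1-\varphi\mid R\Gamma(\cI,\tau)\bigr).
\end{equation}

\begin{lemma}\label{lem:dual}
Let $H\subseteq H'$ be smooth subgroups with Lie algebras $\fh\subseteq\fh'$, and let $g\colon\LS_H\to\LS_{H'}$ be the induced map. Then $g^!\cO$ is free of rank one, with a generator $t$ having the following property. At a $K$-point where $\fh'/\fh$ is a semisimple parameter containing neither $1$ nor $|\cdot|$, the map $g$ is \'etale, so that $g^!\cO=\cO$ canonically, and there $t$ has the value $\kappa(\fh'/\fh)^{-1}$.
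\end{lemma}
\begin{proof}
The stack $X_H=\Maps(B\cI,BH)$ is smooth, with tangent complex $R\Gamma(\cI,\fh)[1]$, and $\LS_H$ is the derived fixed-point stack of Frobenius on $X_H$. So $\LS_H\to X_H$ is a base change of the diagonal of $X_H$, and its dualizing complex is the inverse of the pullback of $\omega_{X_H}$. Thus $\LS_H$ is quasi-smooth, and its dualizing complex over $R$ has a canonical generator $t_H$. In terms of determinants, $t_H$ comes from presenting the tangent complex as the fiber of $1-\varphi$. Put $t=t_H/t_{H'}$.

The relative tangent complex of $g$ is $R\Gamma(\cW,\fh'/\fh)$, which gives the \'etaleness. The relative tangent complex of $X_H\to X_{H'}$ is $R\Gamma(\cI,\fh'/\fh)$. By multiplicativity of determinants, the value of $t$ is $\det(1-\varphi\mid R\Gamma(\cI,\fh'/\fh))^{-1}$, the usual local term of the holomorphic Lefschetz formula. Now apply \eqref{eq:lef}.
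\end{proof}

\subsection{Weights}
\begin{lemma}\label{lem:contract}
Let $H=L\ltimes U$ with $L$ reductive and $U$ split unipotent. Let $\xi$ be a central cocharacter of $L$ whose weights on $\mathrm{Lie}\,U$ are positive.
\begin{enumerate}
\item The pullback $R\Gamma(\LS_L,\cO)\to R\Gamma(\LS_H,\cO)$ is an isomorphism.
\item Let $\mathcal G$ be a perfect complex on $\LS_H$ whose restriction to $\LS_L$ has only negative $\xi$-weights. Then $R\Gamma(\LS_H,\mathcal G)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conjugation by $\xi$ extends to an action of the monoid $\mathbb A^1$ on $H$ by group endomorphisms, with $0$ acting as the projection to $L$. So the monoid acts on $Y_H$. Hence $\cO(Y_H)$ has weights $\le0$, and its weight zero part is $\cO(Y_L)$.

Let $V$ be a bounded complex of $H$-modules with weights $\le 0$. The augmentation ideal of $\cO(U)$ has negative weights, so the cobar complex shows that the weight zero part of $R\Gamma(U,V)$ is $V_0$. Since $\xi$ is central in $L$, we get $R\Gamma(H,V)=R\Gamma(L,V_0)$. This proves (1).

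For (2), let $V$ be the perfect graded $\cO(Y_H)$-module defined by $\mathcal G$. Its weights are bounded above. Its part of highest weight is unchanged by $-\otimes_{\cO(Y_H)}\cO(Y_L)$. So all its weights are negative.
\end{proof}

\subsection{A spectral geometric lemma}
For a parabolic $Q\subseteq\hat G$, the map $\pi_Q\colon\LS_Q\to\LS_{\hat G}$ is representable and proper. So
\[
\cF_Q\coloneqq\pi_{Q*}\cO
\]
is a bounded coherent complex. Let $Q'$ be a second parabolic. Put
\[
Z=\LS_Q\times_{\LS_{\hat G}}\LS_{Q'}=\Maps(B\cW,Q\backslash\hat G/Q'),
\]
and let $\cE$ be the $!$-pullback of $\cO$ along $Z\to\LS_{Q'}$. It is bounded below. Adjunction and base change give
\begin{equation}\label{eq:hom}
R\Hom(\cF_Q,\cF_{Q'})=R\Gamma(Z,\cE).
\end{equation}
Evaluation at the base point maps $Z$ to $Q\backslash\hat G/Q'$. We filter \eqref{eq:hom} by cohomology with supports in the preimages of the closed sets $\{d(w)\le d\}$, where $d(w)$ is the dimension of the orbit $w$ in $\hat G/Q'$. For $w$ in the Weyl group, write $H_w=Q\cap wQ'w^{-1}=L_w\ltimes U_w$, with $L_w$ the Levi factor containing $\hat T$.

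\begin{thm}\label{thm:spectral}
The $d$-th graded piece of this filtration is
\[
\bigoplus_{d(w)=d}R\Gamma(\LS_{L_w},\cO)\cdot t_w,
\]
where $t_w$ is the generator attached by Lemma \ref{lem:dual} to $H_w\subseteq wQ'w^{-1}$.
\end{thm}
\begin{proof}
Conjugating $Q'$, we may assume $w=1$, and we drop it from the notation. Choose an open substack $\mathcal V\subseteq Q\backslash\hat G/Q'$ in which the orbit $BH$ is closed, and let $Z^\circ=\Maps(B\cW,\mathcal V)$ be its preimage. The normal bundle of $BH$ is $\fv=\hat{\mathfrak g}/(\fq+\fq')$. The closed immersion $\LS_H\to Z^\circ$ factors as
\[
\LS_H\xrightarrow{\ j\ }Z'\coloneqq Z^\circ\times_{\mathcal V}BH\xrightarrow{\ i\ }Z^\circ ,
\]
and $j$ is an isomorphism on classical truncations. By Lemma \ref{lem:dual} we have $j^!i^!\cE=\cO\cdot t$. We claim that
\begin{equation}\label{eq:local}
R\Gamma(\LS_H,j^!i^!\cE)\longrightarrow R\Gamma_{Z'}(Z^\circ,\cE)
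\end{equation}
is an isomorphism.

Let $\xi$ be the sum of two cocharacters of $\hat T$ which define $Q$ and $Q'$. It is central in $L$, has positive weights on $\mathrm{Lie}\,U$, and has negative weights on $\fv$.

The immersion $BH\to\mathcal V$ is regular. The powers of its ideal give an exhaustive increasing filtration of the target of \eqref{eq:local}, with graded pieces
\[
R\Gamma\bigl(Z',\ i^!\cE\otimes(\Sym^k\fv^\vee)^\vee\bigr),\qquad k\ge0 .
\]
Here cohomology commutes with the colimit because its terms are uniformly bounded below.

The conormal complex of $j$ is the perfect complex
\[
\mathcal N=\mathrm{cofib}\bigl(\fv^\vee\to R\Gamma(\cW,\fv)^\vee\bigr).
\]
Invariants inject into $\fv$ at every point, so $\mathcal N$ is $1$-connective. Hence so is the ideal of $j$. By Quillen's convergence theorem \cite[III.3.3]{Ill}, the derived adic filtration of $\cO_{Z'}$ has graded pieces $j_*\Sym^m\mathcal N$, and its $m$-th step is $m$-connective. Since $i^!\cE$ is bounded below, applying $R\mathcal Hom(-,i^!\cE)$ gives an exhaustive increasing filtration of $i^!\cE$.

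Altogether, the target of \eqref{eq:local} is built from the complexes
\[
R\Gamma\bigl(\LS_H,\ (\Sym^k\fv^\vee\otimes\Sym^m\mathcal N)^\vee\bigr),\qquad k,m\ge0 ,
\]
and the source is the term $k=m=0$. On $\LS_L$, both $\fv^\vee$ and $\mathcal N$ have only positive weights. So all the other terms vanish by Lemma \ref{lem:contract}(2). This proves the claim, and Lemma \ref{lem:contract}(1) finishes the proof.
\end{proof}

Return to $\hat G=\GL_n$. Let $\hat Q_\lambda$ be the \emph{lower} block triangular parabolic of type $\lambda$, and put $\cF_\lambda=\cF_{\hat Q_\lambda}$. By Lemma \ref{lem:contract}(1), we have $R\Gamma(\LS_n,\cF_\lambda)=\fZ_\lambda$.

\begin{cor}\label{cor:spec}
The complex $R\Hom(\cF_\lambda,\cF_\mu)$ lies in degree zero. The global sections functor is injective on $\Hom(\cF_\lambda,\cF_\mu)$, and the images of these modules form a Schur system.
\end{cor}
\begin{proof}
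By Theorems \ref{thm:spectral} and \ref{thm:known}(1), the graded pieces are the modules $\fZ_w\cdot t_w$, placed in degree zero. This gives the first statement.

Let $\rho$ be regular. The fiber of $\LS_{\hat Q_\lambda}$ over $\rho$ is the set of $\lambda$-labelings. By Lemma \ref{lem:dual}, the proper map $\pi_{\hat Q_\lambda}$ is \'etale at these points. Hence it is finite \'etale near $\rho$, and likewise for $\mu$. The fiber of $Z$ is then the set of pairs $(\alpha,\beta)$, and near these points $\cE=\cO$ canonically. A section $\theta\in H^0(Z,\cE)$ acts by pulling back to $Z$, multiplying, and taking the trace. So its values at the points $(\alpha,\beta)$ form a kernel for the induced map $\fZ_\lambda\to\fZ_\mu$.

If $\theta$ lies in the $d$-th step of the filtration, this kernel has order at most $d$. If moreover $\theta$ has component $ft_w$, its $w$-symbol is the value of $ft_w$, since $\LS_{H_w}\to Z$ is an open immersion near the points in question. At $(\alpha,\beta)$, the parameter $\fq'/\fh_w$ is the sum of the $\rho_b\otimes\rho_a^\vee$ with $\alpha(b)<\alpha(a)$ and $\beta(b)\ge\beta(a)$. By Lemma \ref{lem:dual} the symbol is therefore $cf$. We conclude as in Proposition \ref{prop:rep}.
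\end{proof}

\section{The Langlands functor}

\subsection{Uniqueness of Schur systems}

\begin{prop}\label{prop:unique}
There is at most one Schur system.
\end{prop}
\begin{proof}
Let $\cH$ be a Schur system. Suppose that $\nu$ refines $\lambda$. Among the positions of a $\nu$-flag and a $\lambda$-flag there is a unique one of smallest dimension, in which the first flag refines the second. We apply Definition \ref{def:schur}(2) to this position. It shows that $\cH$ contains:
\begin{itemize}
\item multiplication by any element of $\fZ_\lambda$, on taking $\nu=\lambda$;
\item the operator $\mathrm{res}\colon\fZ_\lambda\to\fZ_\nu$ whose kernel is $1$ in this position and $0$ elsewhere;
\item the operator $\mathrm{tr}\colon\fZ_\nu\to\fZ_\lambda$ whose kernel is $c$ in this position and $0$ elsewhere.
\end{itemize}
None of these operators depends on $\cH$. It suffices to show that their composites span $\cH$.

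Fix a position $w$ for $(\lambda,\mu)$. List its non-zero entries $w_{ij}$ in the lexicographic order of $(i,j)$ to get a refinement $\nu$ of $\lambda$. List them in the lexicographic order of $(j,i)$ to get a refinement $\nu'$ of $\mu$. Pass from $\nu$ to $\nu'$ by a shortest sequence of swaps of adjacent entries. To the $k$-th swap attach the operator $x_k=\mathrm{res}\circ\mathrm{tr}$, taken through the composition in which the two entries are merged. For $f\in\fZ_\nu=\fZ_w$, put
\[
b_w(f)=\mathrm{tr}\circ x_r\circ\cdots\circ x_1\circ f\circ\mathrm{res}\ \in\ \cH(\lambda,\mu).
\]
Its kernel at $(\beta,\alpha)$ is a sum over chains of $\rho$-stable flags leading from $\alpha$ to $\beta$. In such a chain one first refines $\alpha$ to type $\nu$, then at each swap replaces one subspace, and finally coarsens from type $\nu'$ to type $\mu$.

Let $S$ be the variety of all such chains starting at $\alpha$, stable or not. It is an iterated bundle of partial flag varieties. The swapped pairs of entries are those with $i<i'$ and $j>j'$, so
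\[
\dim S=\sum_{i=i',\,j>j'}w_{ij}w_{i'j'}+\sum_{i<i',\,j>j'}w_{ij}w_{i'j'}=d(w).
\]
The map from $S$ to flags of type $\mu$ is equivariant for the stabilizer of $\alpha$. Its image contains the orbit $w$, as one sees by splitting the flag and interchanging summands. So the image is the closure of this orbit, and $b_w(f)$ has zero symbol at every other position $w'$ with $d(w')\ge d(w)$.

The preimage of the orbit $w$ is irreducible and has finite fibers over it. Since the stabilizer of a point of the orbit is connected, each fiber is a single point. So for $(\alpha,\beta)$ in position $w$ there is exactly one chain. It starts from the labeling $(\alpha,\beta)$ and permutes the blocks. In this chain, the swaps contribute the factors of \eqref{eq:c} with $\beta(b)>\beta(a)$, and the final $\mathrm{tr}$ contributes those with $\beta(b)=\beta(a)$. Thus the $w$-symbol of $b_w(f)$ is $cf$.

By Definition \ref{def:schur}(2) and induction on the order, the operators $b_w(f)$ span $\cH(\lambda,\mu)$.
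\end{proof}

\subsection{Proof of the main theorem}
Everything above applies, factor by factor, to a product $M$ of general linear groups. If $M$ is the Levi of $Q=Q_\lambda$, and $\varrho\colon\LS_{\hat Q_\lambda}\to\LS_{\hat M}$ is the projection, put $\Eis_Q=\pi_{\hat Q_\lambda*}\varrho^*$. The map $\varrho$ is quasi-smooth. So $\Eis_Q$ preserves bounded coherent complexes, and it extends to $\IndCoh$.

\begin{thm}\label{thm:main}
For every Noetherian $R$-algebra $A$ and every product $M$ of general linear groups, there is a fully faithful $\fZ_M$-linear functor
\[
\LL_M\colon\Rep(M(F),A)\hookrightarrow\IndCoh(\LS_{\hat M,A})
\]
which preserves colimits and compact objects, with $\LL_M(\Gamma_M)=\cO$. For $G=\GL_n$ and $Q=Q_\lambda$ with Levi $M$, there is an isomorphism
\[
\LL_G\circ i_Q\simeq\Eis_Q\circ\LL_M .
\]
The image of $\LL_G$ is generated under colimits and shifts by the complexes $\cF_\lambda$.
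\end{thm}
\begin{proof}
First let $A=R$. We write the construction for $\GL_n$. Put $\Pi=\bigoplus_\lambda\Pi_\lambda$ and $\cF=\bigoplus_\lambda\cF_\lambda$. By Proposition \ref{prop:rep}, Corollary \ref{cor:spec} and Proposition \ref{prop:unique}, the rings $\End(\Pi)$ and $\End(\cF)$ are the same subring of $\End_R(\bigoplus_\lambda\fZ_\lambda)$. Call it $\cH$. Since $R\End(\cF)$ lies in degree zero, it equals $\cH$ as an $E_1$-algebra over $\fZ_G$.

By Lemma \ref{lem:gen}, the functor $R\Hom(\Pi,-)$ identifies our factor of $\Rep(G,R)$ with the derived category of right $\cH$-modules. Define
\[
\LL_G=R\Hom(\Pi,-)\otimes_{\cH}\cF .
\]
The object $\cF$ is compact in $\IndCoh$ and has endomorphism algebra $\cH$. So $\LL_G$ is fully faithful and preserves compact objects. It sends $\Pi_\lambda$ to $\cF_\lambda$, and in particular it sends $\Gamma_G=\Pi_{(n)}$ to $\cO$. Taking the product over all connected components gives the functor on the whole category.

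For $\nu$ refining $\lambda$, let $\Pi^M_\nu$ and $\cF^M_\nu$ be the generators for $M$. We have $i_Q\Pi^M_\nu=\Pi_\nu$ by transitivity of induction, and $\Eis_Q\cF^M_\nu=\cF_\nu$ by base change. On these objects, the natural isomorphism $\VV\circ i_Q\simeq\VV$ and the pullback map $R\Gamma\to R\Gamma\circ\Eis_Q$ are the identity of $\fZ_\nu$, after rescaling by an automorphism of $\Pi_\nu$ if necessary. So both $\LL_G\circ i_Q$ and $\Eis_Q\circ\LL_M$ send a morphism between generators to the unique morphism that induces the same operator. The mapping spaces involved are discrete, and both functors preserve colimits. Hence they are isomorphic.

Now let $A$ be general. The objects $\Pi_\lambda\otimes A$ are compact projective generators, and the complexes $\cF_\lambda\otimes_RA$ are bounded and coherent. The ring $A$ has Tor-dimension at most one over $R$. So both endomorphism algebras are the derived tensor product $\cH\otimes_RA$, which is discrete because $\cH$ is torsion-free. The same construction applies.
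\end{proof}

\section{Principal series}

Let $G$ be any split reductive group over $F$, with Borel subgroup $B$, maximal torus $T$ and Weyl group $W$. Let $\hat B\supset\hat T$ be the Borel subgroup of $\hat G$ whose roots are the negative coroots. By class field theory, $\fZ_T=R[T(F)/T']$ for an open pro-$p$ subgroup $T'$. This subgroup becomes arbitrarily small as the subgroup fixed in Section \ref{sec:rep} shrinks. Put $\Pi=i_B\fZ_T$. It is compact and projective by second adjointness, and $\VV\Pi=\fZ_T$.

\begin{thm}\label{thm:ps}
The algebra $R\End(\cF_{\hat B})$ lies in degree zero and is isomorphic to $\End(\Pi)$, compatibly with the action of $\fZ_T$. Hence the subcategory of $\Rep(G(F),R)$ generated by $\Pi$ embeds fully faithfully in $\IndCoh(\LS_{\hat G})$.
\end{thm}
\begin{proof}
Call a character $\chi\colon\fZ_T\to K$ regular if its stabilizer in $W$ is trivial and $\chi\circ\alpha^\vee\notin\{1,|\cdot|\}$ for all roots $\alpha$. Such characters are dense. They take the place of labelings in \S\ref{ss:kernels}. The pair $(\chi,w\chi)$ has position $w$, the number $d(w)$ is the length, and
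\[
c(\chi,w\chi)=\prod_{\alpha>0,\ w\alpha<0}\kappa(\chi\circ\alpha^\vee)^{-1}.
\]

The proof of Proposition \ref{prop:rep} applies with $M=M'=L=T$. The maps $\iota$ and $\iota'$ are not needed, and the local coefficient is the product of the Tate factors $\gamma(0,\chi\circ\alpha^\vee,\psi)$, up to a unit \cite{Sha81}. The proof of Corollary \ref{cor:spec} applies as well, since the Borel subgroups containing the image of a regular $\chi$ are exactly those containing $\hat T$. So $R\End(\cF_{\hat B})$ lies in degree zero, and both algebras embed in $\End_R(\fZ_T)$ as subrings satisfying Definition \ref{def:schur}.

Both subrings contain $\fZ_T$. For each simple reflection $s$, each of them contains an operator $\theta_s$ supported in positions $1$ and $s$, with $s$-symbol $c$. The two choices of $\theta_s$ differ by an operator supported in position $1$. Such an operator is multiplication by its value on $1\in\fZ_T$, so it lies in $\fZ_T$. Hence $\theta_s$ lies in both subrings.

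A product of the $\theta_s$ along a reduced word for $w$ has $w$-symbol $c$, and its other non-zero symbols occur in smaller length. So $\fZ_T$ and the $\theta_s$ generate both subrings, and these are equal. The last assertion follows as in Theorem \ref{thm:main}.
\end{proof}

Now take the tame case $P=1$. For a complex $\sigma$ of $\fZ_T$-modules, put
\[
\Eis(\sigma)=\pi_{\hat B*}(\cO\otimes_{\fZ_T}\sigma),
\]
viewed as a quasi-coherent complex. The coherent Springer sheaves of \cite{Zhu20} are
\[
\CohSpr^{\mathrm{tame}}=\Eis(\fZ_T),\qquad\CohSpr^{\mathrm{unip}}=\Eis(\sigma_0),\qquad \sigma_0=R[T(F)/T(\cO_F)].
\]

\begin{cor}\label{cor:hecke}
The isomorphisms of Hecke algebras in Theorem \ref{thm:intro2} hold.
\end{cor}
\begin{proof}
We have $\cInd_{I(1)}^GR\simeq i_B\fZ_T$ and $\cInd_I^GR\simeq i_B\sigma_0$; see \cite{Dat}. So the first isomorphism is Theorem \ref{thm:ps}.

For the second, let $\cH=\End(\Pi)$. It is free over $\fZ_T$ by the filtration above. We identify the derived category of $\cH$-modules with the subcategory generated by $\Pi$. Let $\Psi=-\otimes_{\cH}\cF_{\hat B}$, now with values in quasi-coherent complexes. Its right adjoint is $\Psi^R=R\Hom(\cF_{\hat B},-)$, and $\Psi\circ i_B=\Eis$. It suffices to show that the unit
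\[
i_B\sigma\to\Psi^R\Eis(\sigma)
\]
is an isomorphism for $\sigma=\sigma_0$.

The unit is an isomorphism for $\sigma=\fZ_T$. The functor $\Eis$ has bounded amplitude, because $\LS_{\hat B}\to\LS_{\hat T}$ is quasi-smooth. So there is a constant $C$ such that the cone of the unit lies in degrees $\ge k-C$ whenever $\sigma$ lies in degrees $\ge k$. The trivial $R[T(\FF_q)]$-module $R$ has a right resolution by finite free modules. Hence $\sigma_0$ has one over $\fZ_T$. Truncating this resolution, we see that the cone for $\sigma_0$ lies in arbitrarily high degrees. So it vanishes.
\end{proof}

\appendix
\section{Gamma factors in families}

Let $\fZ_m$ be the ring attached to $\GL_m$. We use the following theorem of Helm--Moss \cite{HMg,HM}, applied to the universal parameter over $\cO(Y_{\GL_m})$. There is a quotient $\gamma(X)$ of Laurent polynomials over this ring, whose denominator has invertible first and last coefficients, which specializes at every $K$-point $\tau$ to the Deligne--Langlands factor $\gamma(s,\tau,\psi)$, with $X=q^{-s}$.

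\begin{prop}\label{prop:gamma}
There is a unit $u\in\fZ_m^\times$ such that $\gamma(0,\tau,\psi)=u(\tau)\,\kappa(\tau)$ for every semisimple $\tau$ of dimension $m$ containing neither $1$ nor $|\cdot|$.
\end{prop}
\begin{proof}
Expand $\gamma(X)$ as a Laurent series. Its coefficients are conjugation invariant on $K$-points, so they lie in $\fZ_m$. The functional equation $\gamma(s,\tau,\psi)\gamma(1-s,\tau^\vee,\psi^{-1})=1$ shows that the same holds for $\gamma(X)^{-1}$. Thus $\gamma(X)\in\fZ_m(\!(X)\!)^\times$.

For the universal parameter, the series
\[
\kappa(X)=\det\bigl(1-X\varphi\mid R\Gamma(\cI,\tau)\bigr)
\]
lies in $1+X\fZ_m[\![X]\!]$. So $u(X)=\gamma(X)/\kappa(X)$ is a unit of $\fZ_m(\!(X)\!)$. At a semisimple $K$-point, the formula $\gamma(s,\tau,\psi)=\epsilon(s,\tau,\psi)L(1-s,\tau^\vee)/L(s,\tau)$ gives
\[
u(X)=\epsilon(s,\tau,\psi)\det(-qX\Fr\mid\tau^{\cI}).
\]
This is a monomial in $X$. Its degree depends only on the restriction of $\tau$ to inertia, so it takes finitely many values. Since $\fZ_m$ is reduced and flat over $R$, both $u(X)$ and $u(X)^{-1}$ are Laurent polynomials. Take $u=u(1)$.
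\end{proof}

\end{document}
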